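\documentclass[12pt,a4paper]{amsart}
\usepackage[hmargin=30mm,vmargin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\asdim}{asdim}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\hd}{hd}
\DeclareMathOperator{\vcd}{vcd}
\DeclareMathOperator{\diam}{diam}
\newcommand{\AN}{\operatorname{asdim}_{\mathrm{AN}}}

\begin{document}

\title{Asymptotic dimension of coarse median spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a geodesic coarse median space of finite rank and bounded geometry has finite asymptotic dimension, with linear control. This settles a conjecture of Arzhantseva, Niblo, Wright and Zhang; without a local hypothesis the conjecture is false. We also compute the dimension. For a coarse median group of finite rank it equals the virtual cohomological dimension whenever the latter is finite. In particular, the mapping class group of a closed surface of genus $g\geq2$ has asymptotic dimension $4g-5$.
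\end{abstract}
\maketitle

\section{Introduction}

Asymptotic dimension is Gromov's large scale counterpart of covering dimension \cite{Gr}; see \cite{BD} for a survey. It is finite for hyperbolic groups, for finite dimensional CAT(0) cube complexes \cite{Wr}, for mapping class groups \cite{BBF} and, more generally, for hierarchically hyperbolic groups \cite{BHS}. All of these are coarse median spaces of finite rank in the sense of Bowditch \cite{Bo1}: their finite subsets can be approximated by cube complexes of bounded dimension.

Much less has been known about coarse median spaces in general. \v{S}pakula and Wright \cite{SW} proved Property~A for those that are geodesic, uniformly locally finite and of finite rank. Arzhantseva, Niblo, Wright and Zhang \cite{ANWZ} showed that the asymptotic dimension function $\ad_X$ of such a space is subexponential, which to our knowledge has remained the best general bound. They conjectured that every geodesic coarse median space of finite rank has finite asymptotic dimension.

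Some local hypothesis must be read into this conjecture, since infinite dimensional real hyperbolic space has rank one and contains every $\mathbb H^n$. We prove the conjecture under a hypothesis that is plainly necessary, namely that the dimension is finite at a single scale. The conclusion holds for the asymptotic Assouad--Nagata dimension $\AN$, the linearly controlled version of $\asdim$.

\begin{thm}\label{thmA}
Let $X$ be a geodesic coarse median space of rank at most $\nu$, where $\nu\geq2$. There is a number $\lambda_0$, depending only on $\nu$ and the parameters of $X$, such that if $N=\ad_X(\lambda_0)+1$ is finite, then
\[ \asdim X\leq\AN X<(2\nu N)^\nu . \]
In particular, $\AN X$ is finite if $X$ has bounded geometry.
\end{thm}

As in the treatment of cube complexes in \cite{ANWZ}, we project annuli onto convex sets and use induction on the rank. The difficulty is that a coarse median space comes with no hyperplanes along which to cut up the image. We construct substitutes on a set of diameter $D$, at all scales above a power of $\log D$. A descent through the scales then removes the dependence on $D$.

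Our second result identifies the dimension. The spaces $\mathbb H^n$ show that the rank does not determine it. For groups the natural candidate is the virtual cohomological dimension, and the equality of the two is discussed by Dranishnikov in \cite{Dr}. For spaces we use a coarse homological dimension $\hd X$, defined in Section~\ref{sec:hd}.

\begin{thm}\label{thmB}
Let $X$ be a geodesic coarse median space of finite rank and bounded geometry. Then $\asdim X=\hd X$. If $G$ is a coarse median group of finite rank with $\vcd G<\infty$, then $\asdim G=\vcd G$.
\end{thm}

For hyperbolic groups this follows from work of Buyalo and Lebedeva \cite{BL}. Mapping class groups are coarse median of finite rank \cite{Bo1}, and Harer computed their virtual cohomological dimension \cite{Ha}. Hence we obtain the following.

\begin{cor}
The mapping class group of the orientable surface of genus $g$ with $p$ punctures has asymptotic dimension $4g-5$ if $g\geq2$ and $p=0$, and $4g-4+p$ if $g,p\geq1$.
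\end{cor}

This was known in genus at most two \cite{BF}. In higher genus the best upper bound was the one in \cite{BHS}, which is quadratic in the complexity of the surface; see \cite{HS} for a recent account. The homological half of our argument does not use medians, and it also gives the next statement.

\begin{thm}\label{thmC}
Let $G$ be a finitely generated group for which $\asdim G$ and $\vcd G$ are finite. Then $\asdim G\leq\vcd G+1$. If $G$ is a CAT(0) group, for instance a Coxeter group, then $\asdim G=\vcd G$.
\end{thm}

We do not determine whether $\AN X=\asdim X$ in Theorem~\ref{thmB}.

Section~2 contains preliminaries. Section~3 gives two criteria for bounding asymptotic dimension, valid in general metric spaces. Section~4 develops infima, gates and thickness in coarse median spaces. Theorem~\ref{thmA} is proved in Section~5, and Theorems~\ref{thmB} and~\ref{thmC} in Section~6.

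\section{Preliminaries}

\subsection{Asymptotic dimension}
Let $X$ be a metric space. Balls are closed, and logarithms are to base $2$. An \emph{$N$-colouring} of $Y\subseteq X$ is a map from $Y$ to a set of $N$ colours. Two points lie in the same \emph{$r$-component} if they are joined by a sequence of points of one colour with steps of length at most $r$.

We have $\asdim X\leq n$ if for every $r$ there is an $(n+1)$-colouring of $X$ with uniformly bounded $r$-components. If for some $C$ and all large $r$ the bound can be taken to be $Cr$, then $\AN X\leq n$. Both dimensions are quasi-isometry invariants.

Let $\ad_X(\lambda)+1$ be the least $N$ for which $X$ has a uniformly bounded cover with every $\lambda$-ball meeting at most $N$ members. This is the function $\widetilde{\ad}_X$ of \cite{ANWZ}. It is finite if $X$ has bounded geometry, and it is at most $\asdim X+1$.

We use two further standard descriptions of the inequality $\asdim X\leq n$ \cite{BD}. One is that for every $\lambda$ there is a uniformly bounded cover of multiplicity at most $n+1$ such that every $\lambda$-ball lies in a member. The other is that for every $\varepsilon$ there is such a cover whose nerve, with the $\ell^1$ metric, receives an $\varepsilon$-Lipschitz map from $X$ given by a subordinate partition of unity.

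\subsection{Coarse homological dimension}\label{sec:hd}
A \emph{$k$-simplex of scale $t$} is a tuple $(x_0,\dots,x_k)$ of diameter at most $t$. Let $C_k(t)$ be the free abelian group on these, with the usual boundary map and the $\ell^1$ norm. A homomorphism $\Theta\colon C_k(t)\to C_{k'}(\infty)$ is \emph{controlled by $T$} if, for every simplex $\sigma$, we have $\|\Theta\sigma\|\leq T$ and the vertices of $\sigma$ and $\Theta\sigma$ together have diameter at most $T$.

\begin{defn}
We write $\hd X\leq n$ if for every finite $t$ there are controlled homomorphisms $\Theta\colon C_k(t)\to C_{k+1}(\infty)$, $k\geq0$, such that the chain map
$\Phi=\mathrm{id}-\partial\Theta-\Theta\partial$
vanishes in all degrees greater than $n$.
\end{defn}

This is a variant of the coarse cohomological dimensions studied in \cite{Dr}. It is a quasi-isometry invariant, because the prism operator between the identity and a map at bounded distance from it is controlled.

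\begin{lem}\label{hd}
\begin{enumerate}[(1)]
\item $\hd X\leq\asdim X$.
\item $\hd G\leq\vcd G$ for every finitely generated group $G$.
\item A connected graph with $\hd X=0$ is bounded.
\end{enumerate}
\end{lem}

\begin{proof}
(1) If $\asdim X\leq n$, there is a map $\phi\colon X\to X$ of bounded displacement taking at most $n+1$ values on each $t$-ball. Order $X$ linearly. Let $\Phi\sigma$ be $\phi(\sigma)$ in increasing order, with the sign of the rearrangement, and let it be zero if $\phi(\sigma)$ has a repetition. Inductively, let $\Theta\sigma$ be the cone from the first vertex of $\sigma$ over $\sigma-\Phi\sigma-\Theta\partial\sigma$.

(2) Passing to a subgroup of finite index, assume that $\mathbb Z$ has a projective $\mathbb ZG$-resolution of length $n$. The identity of the resolution $C_*(\infty)$ is then equivariantly homotopic to a chain map that factors through it. The homotopy is controlled on $C_k(t)$, which has finitely many orbits of simplices.

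(3) Take $t=1$. Then $\Phi x=\Phi y$ for adjacent $x,y$, so the nonzero chain $\Phi x$ is independent of $x$. It is supported uniformly close to $x$.
\end{proof}

\subsection{Coarse median spaces}
A finite median algebra $\Pi$ is the vertex set of a CAT(0) cube complex. We call its hyperplanes \emph{walls}. Its rank is the largest number of pairwise crossing walls.

Fix $o\in\Pi$, and let $[a]$ be the set of walls separating $a$ from $o$. Write $h\leq h'$ if $h=h'$ or $h$ separates $o$ from $h'$. The set $[\mu(a,b,c)]$ consists of the walls lying in at least two of $[a],[b],[c]$. Each $[a]$ is downward closed, and each of its downward closed subsets has the form $[p]$. Two walls of $[a]$ cross if and only if they are incomparable.

\begin{defn}[\cite{Bo1}]
A map $\mu\colon X^3\to X$ is a \emph{coarse median of rank at most $\nu$}, with \emph{parameters} $K$ and $H\colon\mathbb N\to[0,\infty)$, if the following hold.
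\begin{itemize}
\item[(C1)] $d(\mu(a,b,c),\mu(a',b',c'))\leq K\big(d(a,a')+d(b,b')+d(c,c')\big)+H(0)$.
\item[(C2)] For every $A\subseteq X$ with $1\leq|A|\leq p$ there are a finite median algebra $\Pi$ of rank at most $\nu$ and maps $\pi\colon A\to\Pi$, $\iota\colon\Pi\to X$ such that $d(a,\iota\pi a)\leq H(p)$ and $d(\iota\mu(x,y,z),\mu(\iota x,\iota y,\iota z))\leq H(p)$ for all $a\in A$ and $x,y,z\in\Pi$.
\end{itemize}
\end{defn}

We may assume that $\mu$ is symmetric and that $\mu(a,a,b)=a$. Coarse medians and their rank transfer along quasi-isometries \cite{Bo1}. So we may replace a geodesic space by a maximal $1$-separated subset, with edges joining points at distance at most $3$. Thus, \emph{a coarse median space will be the vertex set of a connected graph}, of bounded degree in the case of bounded geometry. We always take $\nu\geq2$.

Constants in $O(\cdot)$ depend only on $K,H,\nu$ and on constants in the hypotheses of the statement concerned. They never depend on the base point. A \emph{model} is an approximation (C2) of a set $A$ of size $O(1)$, with $\Pi$ generated by $\pi A$, so that $|\Pi|=O(1)$. We use the same letter for $a\in A$ and $\pi a$, and for $b\in\Pi$ and $\iota b$. A median expression of bounded length has the same value in $X$ and in $\Pi$, up to distance $O(1)$.

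The \emph{weight} $|h|$ of a wall is the largest distance in $X$ between the ends of an edge dual to $h$. If $w$ is the largest weight of a wall separating $a$ from $b$, then
\begin{equation}\label{weights}
d(a,b)=O(w+1)\qquad\text{and}\qquad w=O(d(a,b)+1).
\end{equation}
For the first estimate, follow a geodesic in $\Pi$. For the second, if $\{u,v\}$ is an edge dual to a separating wall, then $\{\mu(u,v,a),\mu(u,v,b)\}=\{u,v\}$ in $\Pi$, and (C1) applies.

A wall is \emph{light} if its weight is $O(1)$, and \emph{heavy} otherwise. More precisely, in each argument the threshold is taken above the finitely many constants that occur. Given a base point $o\in X$, we write
\[ a\wedge b=\mu(o,a,b),\qquad a\approx b\ \text{ if }d(a,b)=O(1),\qquad a\preceq b\ \text{ if }a\wedge b\approx a . \]
In a model, $[a\wedge b]=[a]\cap[b]$, and $a\preceq b$ says that all walls in $[a]\setminus[b]$ are light. Since $\approx$ and $\preceq$ are metric relations, they can be proved in one model and used in another. They are transitive at the cost of a larger constant, and we compose them only boundedly many times.

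\section{Two criteria for asymptotic dimension}

\subsection{From bounded sets to the whole space}
The first criterion rests on the finite union theorem \cite{BD}, used as in the work of Buyalo and Lebedeva on self-similar spaces \cite{BL}.

\begin{prop}\label{local}
Let $X$ be a metric space and let $N,C,\nu\geq1$. Suppose that, whenever $D\geq2$ and $r\geq C(\log D)^\nu$, every finite subset of diameter at most $D$ has an $N$-colouring whose $r$-components have diameter at most $Cr$. Then $\AN X<N$.
\end{prop}

\begin{proof}
Let $A,B$ be disjoint sets coloured from the same palette, and let $R\geq r$. Suppose that the $r$-components of $A$ have diameter at most $R$ and the $3R$-components of $B$ have diameter at most $3CR$. Along a monochromatic $r$-sequence in $A\cup B$, successive points of $B$ are at most $R+2r\leq3R$ apart. Hence the $r$-components of $A\cup B$ have diameter at most $3CR+2(R+r)\leq7CR$.

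Put $Q=(7C)^N$, and choose $r_0\geq1$ such that $r\geq C(\log(Q^2r))^\nu$ for all $r\geq r_0$. We claim that, for $r\geq r_0$, every finite $Y\subseteq X$ has an $N$-colouring whose $r$-components have diameter at most $Qr$. This is trivial if $r\geq\diam Y$, so it suffices to deduce the claim for $r$ from the claim for $Qr$.

Let $Y_1,\dots,Y_N$ be the colour classes at scale $Qr$. Each is a union of sets of diameter at most $Q^2r$, more than $Qr$ apart. So, for every $s\in[r,Qr]$, the hypothesis gives an $N$-colouring of $Y_i$ whose $s$-components have diameter at most $Cs$. Recolour $Y_i$ using $s=3(7C)^{i-1}r$. By the first paragraph and induction, the $r$-components of $Y_1\cup\dots\cup Y_i$ have diameter at most $(7C)^ir$. This proves the claim. It passes from finite subsets to $X$ by compactness of the space of $N$-colourings.
\end{proof}

\subsection{A homological characterization}

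\begin{defn}
A \emph{radial flow} on a metric space $X$ consists of a function $\rho\colon X\to\mathbb N$ with bounded sublevel sets, maps $f_j\colon X\to X$ for $j\geq0$ with $f_0=\mathrm{id}$, and a constant $\kappa\geq1$, such that for all $x,y,j$:
\begin{enumerate}[i)]
\item $|\rho(x)-\rho(y)|$ and $d(f_jx,f_jy)$ are at most $\kappa d(x,y)+\kappa$;
\item $d(f_jx,f_{j+1}x)\leq\kappa$;
\item $|\rho(f_jx)-\max\{\rho(x)-j,0\}|\leq\kappa$.
\end{enumerate}
\end{defn}

\begin{thm}\label{hom}
Let $X$ be a metric space with $\asdim X<\infty$ and $\hd X\leq n$, where $n\geq1$. Then $\asdim X\leq n+1$. If $X$ has a radial flow, then $\asdim X\leq n$.
\end{thm}

We lower the dimension by one at a time. That a bounded integral primitive of an obstruction cocycle is enough for this is Dranishnikov's idea \cite{Dr}. We obtain such a primitive by rounding a real one, a device familiar from quantitative topology \cite{CDMW}. The flow is needed to control the rounding error in the last step.

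Fix $m\geq n$, and assume that $m>n$ or that $X$ has a radial flow. A cochain of scale $t$ is a real function on simplices of scale $t$. For each $s$, fix $\Theta_s,\Phi_s$ as in the definition of $\hd$, and a number $T(s)\geq s$ controlling both in degrees up to $m+1$. For a cocycle $\zeta$ of degree $m$ or $m+1$ and scale $T(s)$, we have
\begin{equation}\label{htpy}
\zeta-\Phi_s^*\zeta=\delta\Theta_s^*\zeta\qquad\text{at scale }s.
\end{equation}
Since $\Phi_s$ vanishes in degree $m+1$, the pullback $\Phi_s^*\gamma$ of \emph{any} $m$-cochain $\gamma$ is a cocycle of scale $s$. If $X$ has a flow, the \emph{level} of a simplex is the value of $\rho$ at its first vertex.

\begin{lem}\label{round}
For every $t\geq1$ there are $t^*\geq t$ and $R$ with the following property. Let $\zeta$ be an $m$-cocycle of scale $t^*$; if $m=n$, assume that it vanishes at levels up to $R$. Then, at scale $t$,
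\[ \zeta=k+\delta a+e, \]
where $k$ is an integral cocycle, $|e|\leq1$, and $k,a,e$ are supported within distance $R$ of the support of $\zeta$.
\end{lem}

\begin{proof}
If $m>n$, take $t^*=T(t)$ and apply \eqref{htpy}, with $k=e=0$.

Suppose that $m=n$. By summing the prism operators between $f_i$ and $f_{i+1}$ for $i<j$, we see that a cocycle $\xi$ of scale $3\kappa s$, where $s\geq1$, is cohomologous to $f_j^*\xi$ at scale $s$. Put
\[ t_1=3\kappa t,\qquad t_2=3\kappa T(t_1),\qquad t^*=T(t_2), \]
and let $\Lambda$ be a large integer. In this proof, $O(1)$ may depend on $X,m,t$ but not on $\Lambda$ or $\zeta$. Each cochain constructed below, including each primitive, is supported within a distance of the support of $\zeta$ that depends only on $X,m,t,\Lambda$. We choose $R$ last, larger than this distance and so large that all these cochains vanish at levels up to $\kappa$.

Let $\zeta^{(i)}$ agree with $\zeta$ at level $i$ and vanish elsewhere. Then $\zeta_i=\Phi_{t_2}^*\zeta^{(i)}$ is a cocycle of scale $t_2$ supported at levels $i+O(1)$. By \eqref{htpy}, the locally finite sum $\sum_i\zeta_i$ is cohomologous to $\zeta$. Choose $j(i)\in[0,\Lambda)$ with $i+j(i)\in\Lambda\mathbb Z$, and put
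\[ \zeta'=\sum_i f_{j(i)}^*\zeta_i . \]
This is a cocycle of scale $T(t_1)$, cohomologous to $\zeta$. By iii), it is supported at levels in $\Lambda\mathbb Z+O(1)$.

Next, $\zeta'$ is cohomologous at scale $t_1$ to $\Phi_{t_1}^*\zeta'=k+e'$, where
\[ k=\Phi_{t_1}^*\lfloor\zeta'\rfloor,\qquad e'=\Phi_{t_1}^*(\zeta'-\lfloor\zeta'\rfloor). \]
Both are cocycles, $k$ is integral, and $|e'|\leq T(t_1)$. Moreover, $e'$ is supported at levels in $\Lambda\mathbb Z+O(1)$. Finally, $e'$ is cohomologous at scale $t$ to
\[ e=\frac1\Lambda\sum_{j=0}^{\Lambda-1}f_j^*e'. \]
If $\sigma$ has level $i$ and $f_j^*e'(\sigma)\neq0$, then $i-j\in\Lambda\mathbb Z+O(1)$ by iii). Only $O(1)$ values of $j$ contribute, so $|e|=O(1)/\Lambda$. This is at most $1$ for large $\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hom}]
It suffices to show that $\asdim X\leq m+1$ implies $\asdim X\leq m$. Fix $\lambda>0$, and let $\varepsilon>0$ be a constant, depending only on $m$, to be specified below.

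Choose a map $p\colon X\to Z$ to the nerve of a uniformly bounded cover, with $\dim Z\leq m+1$, such that $\|p(x)-p(y)\|_1\leq\varepsilon$ whenever $d(x,y)\leq\lambda$. Order the vertices of $Z$ and choose a point in each member of the cover. For some $t\geq1$, the simplices of $Z$ thereby become simplices of scale $t$ in $X$, and each $x$ is within $t$ of the vertices of the smallest simplex containing $p(x)$.

Take $t^*,R$ from Lemma~\ref{round}, and put
\[ \Theta=\Theta_{t^*},\qquad T=T(t^*),\qquad S=2(m+2)T^2. \]
Let $r$ be large in terms of all these constants. Choose an $(m+2)$-colouring $\chi$ of $X$ with uniformly bounded $r$-components. We regard the colours as the vertices of the standard simplex $\Delta\subset\mathbb R^{m+2}$. Recolouring a bounded set keeps the components uniformly bounded. So, if $m=n$, we may assume that $\chi$ is constant on the $(S+2T)$-neighbourhood of $\{\rho\leq R\}$.

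\smallskip\noindent\emph{Step 1: a bounded integral primitive.}
Let $\varphi(x)\in\Delta$ have coordinates proportional to $\max\{S-d(x,\chi^{-1}(i)),0\}$. Then $\|\varphi(x)-\varphi(y)\|_1\leq2(m+2)d(x,y)/S$. Define
\begin{align*}
c(x_0,\dots,x_{m+1})&=\det(\chi x_0,\dots,\chi x_{m+1}),\\
\bar c(x_0,\dots,x_{m+1})&=\det(\varphi x_0,\dots,\varphi x_{m+1}),\\
\beta(x_0,\dots,x_m)&=\sum_{i=0}^m(-1)^i\det(\varphi x_0,\dots,\varphi x_i,\chi x_i,\dots,\chi x_m).
\end{align*}
The determinant is a cocycle on tuples of points of $\Delta$. So $c$ and $\bar c$ are cocycles, and the prism identity gives $c-\bar c=\delta\beta$. All three cochains vanish on a simplex unless every colour occurs within distance $S$ of it.

A determinant is at most the product of the $\ell^1$ norms of its columns. Hence $|\beta|\leq m+1$. Subtracting one column from another gives $|\bar c|\leq1/T$ at scale $T$, and hence $|\Theta^*\bar c|\leq1$.

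Since $m+1>n$, formula \eqref{htpy} gives $c=\delta\Theta^*c$ and $\bar c=\delta\Theta^*\bar c$ at scale $t^*$. Thus
\[ \zeta=\Theta^*c-\beta-\Theta^*\bar c \]
is a cocycle to which Lemma~\ref{round} applies. Write $\zeta=k+\delta a+e$, and put
\[ b=\Theta^*c-k-\delta\lfloor a\rfloor=\beta+\Theta^*\bar c+e+\delta(a-\lfloor a\rfloor). \]
The first expression shows that $b$ is integral and that $\delta b=c$ at scale $t$. The second shows that $|b|\leq2m+4$. There is also an $R'$, independent of $r$, such that $b$ vanishes on a simplex unless every colour occurs within $R'$ of it.

\smallskip\noindent\emph{Step 2: a map to the sphere.}
The colouring defines a simplicial map $Z\to\Delta$. It sends the $m$-skeleton to $\partial\Delta\cong S^m$, with degree $c(\sigma)$ on the boundary of each $(m+1)$-simplex $\sigma$. On each $m$-simplex $\tau$ with $b(\tau)\neq0$, alter it relative to $\partial\tau$ by the element $-b(\tau)$ of $\pi_m(S^m)=\mathbb Z$. The degree on each $\partial\sigma$ becomes $c(\sigma)-\delta b(\sigma)=0$, so the map extends to $\psi\colon Z\to\partial\Delta$. If $b$ vanishes on all faces of $\sigma$, then $c(\sigma)=0$, and we keep the simplicial map on $\sigma$.

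Make each choice depend only on the colours of the ordered vertices and the values of $b$ on the faces. Then the restrictions of $\psi$ to simplices come from a finite list of continuous maps, which depends only on $m$. Two points of $Z$ at distance at most $\varepsilon<1$ are within $2\varepsilon$ of one point in a common face, namely their normalized coordinatewise minimum. So we can specify $\varepsilon=\varepsilon(m)$ in such a way that their images under $\psi$ are less than $1/(m+2)$ apart.

Let $V_i$ be the set of $x$ for which the $i$-th coordinate of $\psi p(x)$ is positive. No point lies in all $m+2$ of these sets. Every $\lambda$-ball lies in one of them, since some coordinate at its centre is at least $1/(m+2)$. By construction, every point of $V_i$ is within $R'+t$ of a point of colour $i$. As $r>2(R'+t+\lambda)$, we can split $V_i$ according to the unique $r$-component of colour $i$ that is this close, without cutting any $\lambda$-ball contained in $V_i$. The resulting cover is uniformly bounded and has multiplicity at most $m+1$.
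\end{proof}

\section{Infima, gates and thickness}

Throughout this section, $X$ is a coarse median space of rank at most $\nu$ with base point $o$.

\subsection{Infima and gates}
The point of the first lemma is that its constants do not depend on the size of $A$. It is related to Bowditch's work on convex hulls \cite{Bo2}. A similar use of minimax for domination in tournaments appears in \cite{BLT}.

\begin{lem}\label{inf}
There is a number $q=q(\nu)$ such that every nonempty finite $A\subseteq X$ contains points $a_1,\dots,a_q$, not necessarily distinct, with $a_1\wedge\dots\wedge a_q\preceq a$ for all $a\in A$.
\end{lem}

\begin{proof}
Take a model of $o$ and any points $a_0,\dots,a_\nu$. For some $i$ we have $\bigcap_{j\neq i}[a_j]\subseteq[a_i]$. Otherwise, choose $h_i\in\bigcap_{j\neq i}[a_j]\setminus[a_i]$ for each $i$. The walls $h_i$ and $h_j$ cross, as witnessed by $o,a_i,a_j$ and a third point $a_k$. This contradicts the bound on the rank.

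Say that a $\nu$-tuple \emph{dominates} $a$ if its meet is $\preceq a$. Fix the constant so that in every $(\nu+1)$-tuple some entry is dominated by the others, in any order. By sampling $\nu+1$ points independently, we obtain:
\begin{quote}
$(*)$ for every probability measure on $A$, some tuple in $A^\nu$ dominates a set of measure at least $1/(\nu+1)$.
\end{quote}
The minimax theorem now gives a random tuple in $A^\nu$ that dominates each given $a\in A$ with probability at least $1/(\nu+1)$. Let $\xi$ be the average of the distributions of its entries.

Apply $(*)$ repeatedly to $\xi$, conditioned on the points not yet dominated. After a number of steps depending only on $\nu$, the chosen tuples together dominate a set $A'$ with $\xi(A\setminus A')<1/(\nu(\nu+1))$. The random tuple has an entry outside $A'$ with probability less than $1/(\nu+1)$. Hence every $a\in A$ is dominated by a tuple from $A'$. The meet of all entries of the chosen tuples is $\preceq$ every point of $A'$, and therefore $\preceq a$.
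\end{proof}

Write $\inf A$ for such a meet. Since it has only $q$ terms, $A\subseteq A'$ implies $\inf A'\preceq\inf A$. Likewise, $A\subseteq B(y,R)$ implies $d(y,\inf A)=O(R+1)$.

Let $U$ be a finite set containing $o$. The \emph{gate} $gx=g_Ux$ of a point $x\in X$ is the infimum of $U$ formed with base point $x$. Let $a_1,\dots,a_q\in U$ be its terms. A wall separates $x$ from $gx$ exactly when it separates $x$ from every $a_i$. If it is heavy, it then separates $x$ from any given point of $U$, in particular from $o$. In terms of the base point $o$, this says:
\begin{itemize}
\item[(G1)] $[gx]=[x]\cap([a_1]\cup\dots\cup[a_q])$ up to light walls;
\item[(G2)] $a\wedge x\preceq gx$ for every $a\in U$.
\end{itemize}
These give $gx\preceq x$ and $gx\wedge y\preceq gy$ for all $x,y$. Hence:
\begin{itemize}
\item[(G3)] a heavy wall in $[x]\cap[y]$ lies in $[gx]$ if and only if it lies in $[gy]$;
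\item[(G4)] $d(gx,gy)=O(d(x,y)+1)$.
\end{itemize}

The following exhaustion takes the place of the normal balls of \cite{ANWZ}. Let $Y$ be a finite connected subgraph containing $o$, or let $Y=X$ if $X$ is locally finite. Given $L$, put
\begin{equation}\label{exh}
U_0=\{o\},\qquad g_n=g_{U_n},\qquad U_{n+1}=\{y\in Y: d(y,g_ny)\leq L\}.
\end{equation}
Each $g_n$ has bounded image, so each $U_n$ is finite.

\begin{lem}\label{exhaust}
There is a constant $L_0$ such that the following hold for $L\geq L_0$.
\begin{enumerate}[(1)]
\item If $y\in U_n$, $y'\in Y$ and $d(y,y')\leq L/L_0$, then $y'\in U_{n+1}$. In particular, the sets $U_n$ increase and exhaust $Y$.
\item $d(g_nx,g_{n+1}x)=O(L)$ for all $x\in X$.
\end{enumerate}
\end{lem}

\begin{proof}
For $y\in U_n$ we have $g_ny\approx y$ by (G2), so (1) follows from (G4). As $U_n\subseteq U_{n+1}$, (G1) and (G2) give $g_nx\preceq g_{n+1}x$. Conversely, if $a\in U_{n+1}$, then $a\wedge x$ is within $O(L)$ of $g_na\wedge x$, which is $\preceq g_nx$. By (G1), all walls in $[g_{n+1}x]\setminus[g_nx]$ have weight $O(L)$.
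\end{proof}

\subsection{A Lipschitz selection}
Let $\Gamma$ be a finite graph, not necessarily connected. Let $y\mapsto\hat y$ be an arbitrary map from its vertices to $B(o,D)$, where $D\geq2$. Put
\[ m(y,i)=\inf\{\hat y': d_\Gamma(y,y')\leq i\}. \]

\begin{lem}\label{select}
There are a constant $\lambda_0=O(1)$, an integer $D'=O(D)$ and points $z(y)\in X$ such that $m(y,D')\preceq z(y)\preceq\hat y$, and $d(z(y),z(y'))\leq\lambda_0$ whenever $y$ and $y'$ are adjacent.
\end{lem}

\begin{proof}
Write $|p|=d(o,p)$. Choose $D'=O(D)$ with $|m(y,i)|\leq D'$ for all $y,i$. Let $P$ be a union of geodesics from $o$ to the points $m(y,D')$. Each $p\in P\setminus\{o\}$ has a neighbour $p^-\in P$ with $|p^-|=|p|-1$. Define
\[ U_y=\{p\wedge m(y,|p|): p\in P\},\qquad z(y)=g_{U_y}(\hat y). \]
Then $z(y)\preceq\hat y$. Every $a\in U_y$ satisfies $a\preceq\hat y$, and so $a\preceq z(y)$ by (G2). For $p=m(y,D')$ we have $p\preceq m(y,|p|)$. Thus $p$ is within $O(1)$ of a point of $U_y$, and $p\preceq z(y)$.

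If $y,y'$ are adjacent and $p\neq o$, then $m(y,|p|)\preceq m(y',|p^-|)$. Hence
\[ p\wedge m(y,|p|)\preceq p^-\wedge m(y',|p^-|)\preceq z(y'). \]
By (G1), $z(y)\preceq z(y')$. By symmetry, $z(y)\approx z(y')$.
\end{proof}

This fixes the constant $\lambda_0$ of Theorem~\ref{thmA}, up to the change of metric in Section~2.3. The next statement is the only place where we use the hypothesis on $\ad_X$.

\begin{cor}\label{colour}
Suppose that $X$ has a uniformly bounded cover $\mathcal V$ such that every $\lambda_0$-ball meets at most $N$ members. Then $\Gamma$ has an $N$-colouring with the following property. For each monochromatic connected component $B$ there are $y_0\in B$ and $z\in X$ with
\[ m(y_0,D'')\preceq z\preceq\hat y\qquad\text{for all }y\in B. \]
Here $D''=O(D)$, and the constants may depend on $N$ and the mesh of $\mathcal V$.
\end{cor}

\begin{proof}
Apply Lemma~\ref{select} to the graph in which vertices at $\Gamma$-distance at most $N$ are adjacent, and put $D''=ND'$. Choose $V(y)\in\mathcal V$ containing $z(y)$, and let
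\[ \mathcal S_i(y)=\{V(y'): d_\Gamma(y,y')\leq i\}. \]
Every member of $\mathcal S_N(y)$ meets $B(z(y),\lambda_0)$. So $\mathcal S_i(y)=\mathcal S_{i+1}(y)$ for some $0\leq i<N$, and we colour $y$ by such an $i$. If $y,y'$ are adjacent and have colour $i$, then $\mathcal S_i(y')\subseteq\mathcal S_{i+1}(y)=\mathcal S_i(y)$, and conversely. Thus $\mathcal S_i$ is constant on $B$, and all points $z(y)$ with $y\in B$ lie within $\lambda_0$ of one member of $\mathcal V$. Take $z=z(y_0)$ for any $y_0\in B$.
\end{proof}

\subsection{Thickness}
We now measure the largest $j$-dimensional cube in an interval. We shall need estimates with only an additive error, so we measure its sides by
\[ \ell(b,c)=\max_{x,y\in X}d(\mu(x,y,b),\mu(x,y,c)). \]
We have $d(b,c)\leq\ell(b,c)\leq Kd(b,c)+H(0)$. Moving $b$ or $c$ by $O(1)$ changes $\ell(b,c)$ by $O(1)$.

Let $u,a\in X$ and $\mathbf p=(p_1,\dots,p_j)\in X^j$. Put $c_i=a\wedge p_i$. Let $b_i$ be obtained from $u\wedge c_i$ by successively applying the maps $b\mapsto\mu(b,p_k,c_i)$ for $k\neq i$. We call $(b_i,c_i)$ the $i$-th \emph{side}. In a model, $[b_i]\subseteq[c_i]$, and the difference is
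\[ S_i=([a]\cap[p_i])\setminus\Big([u]\cup\bigcup_{k\neq i}[p_k]\Big). \]

\begin{defn}
The \emph{$j$-thickness} of $a$ beyond $u$ is
\[ \theta_j(u,a)=\max_{\mathbf p\in X^j}\ \min_i\ \ell(b_i,c_i). \]
We write $W_j(o,a)=\theta_j(o,a)$, where the first argument of $W_j$ is also the base point.
\end{defn}

The maxima exist because the quantities are bounded integers. Call sets of walls $T_1,\dots,T_j$ \emph{transverse} if every wall of $T_i$ crosses every wall of $T_k$ for $i\neq k$. The sets $S_i$ are transverse, as witnessed by $o,p_i,p_k,a$. Conversely:
\begin{equation}\label{sides}
\text{if $T_1,\dots,T_j\subseteq[a]\setminus[u]$ are transverse, then $T_i\subseteq S_i$ for some $\mathbf p\in\Pi^j$.}
\end{equation}
Indeed, take $[p_i]$ to be the downward closure of $T_i$. Together with \eqref{weights}, this proves the next lemma.

\begin{lem}\label{cross}
If in some model $[a]\setminus[u]$ contains $j$ pairwise crossing walls of weight at least $w$, then $w=O(\theta_j(u,a)+1)$. Conversely, if $\theta_j(u,a)$ exceeds a suitable constant, then every model containing $o,u,a$ and a maximizing tuple has $j$ such walls with $\theta_j(u,a)=O(w)$.
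\end{lem}

In particular, $\theta_{\nu+1}=O(1)$. Now fix a gate map $g=g_U$ and abbreviate $\theta_j(a)=\theta_j(ga,a)$. Then
\[ \theta_1(a)\geq d(a,ga)-O(1),\qquad \theta_j(a)=O(d(a,ga)+1). \]
Part (2) of the following lemma is a coarse form of the classical fact that the antichains of maximum size in a poset form a lattice.

\begin{lem}\label{ultra}
Suppose that $a\preceq y$ and $b\preceq y$. Then
\begin{enumerate}[(1)]
\item $\theta_j(y)\geq\theta_j(a)-O(1)$;
\item $\theta_j(a\wedge b)\geq\min\{\theta_j(a),\theta_j(b)\}-O(\theta_{j+1}(y)+1)$.
\end{enumerate}
\end{lem}

\begin{proof}
Take a model containing $o,a,b,a\wedge b,y$ and their gates, maximizing tuples for $\theta_j(a)$ and $\theta_j(b)$, and pairs of points realizing $\ell$ for all the corresponding sides. Let $w\geq1$ exceed the weights of light walls. Let $T_i$ and $T_i'$ be the sets of walls of weight greater than $w$ in the $i$-th sides for $a$ and for $b$. By (G3), they lie in
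\[ P=\{h\in[y]\setminus[gy]: |h|>w\}. \]

We first show that, for $b',c'\in\Pi$,
\begin{equation}\label{length}
T_i\subseteq[c']\setminus[b']\quad\Longrightarrow\quad\ell(b',c')\geq\theta_j(a)-O(w).
\end{equation}
Let the pair $(x_i,y_i)$ realize $\ell(b_i,c_i)$. Put $x'=\mu(x_i,y_i,b_i)$ and $y'=\mu(x_i,y_i,c_i)$ in $\Pi$, so that $d(x',y')\geq\theta_j(a)-O(1)$. Every wall separating $x'$ from $y'$ lies in $S_i$ and has $x'$ on the side of $o$. Therefore only walls of weight at most $w$ separate $\mu(x',y',b')$ from $x'$, or $\mu(x',y',c')$ from $y'$. Testing $\ell(b',c')$ on the pair $(x',y')$ gives \eqref{length}. The same holds for $T_i'$ and $\theta_j(b)$.

For (1), take $w=O(1)$, apply \eqref{sides} to $T_1,\dots,T_j\subseteq[y]\setminus[gy]$, and use \eqref{length}.

For (2), Lemma~\ref{cross} lets us take $w=O(\theta_{j+1}(y)+1)$ so that $P$ has no antichain of size $j+1$. By Dilworth's theorem \cite{Di}, $P$ is a union of $j$ disjoint chains. If some $T_i$ or $T_i'$ is empty, then the minimum in (2) is $O(w)$ and there is nothing to prove. Otherwise, since a chain meets at most one of $T_1,\dots,T_j$, each $T_i$ lies in a single chain, and different $T_i$ lie in different chains. The same is true of the $T'_i$. Reindex so that $T_i$ and $T_i'$ lie in the same chain.

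Let $T_i''$ be whichever of $T_i,T_i'$ has the lower maximum. Then $T_i''\subseteq[a]\cap[b]$, since $[a]$ and $[b]$ are downward closed. The sets $T_i''$ are transverse. Indeed, suppose that $h\in T_i''$, $h'\in T_k''$ and $h\leq h'$, with $i\neq k$. Then $h$ lies below both $\max T_k$ and $\max T_k'$, although it crosses one of them.

By (G3), $T_i''\subseteq[a\wedge b]\setminus[g(a\wedge b)]$. Now \eqref{sides} and \eqref{length} give (2).
\end{proof}

The last lemma of this section provides the drop in rank.

\begin{lem}\label{drop}
For every $w\geq1$ there is a $w'=O(w)$ such that, for $k\geq1$,
\[ z\preceq y,\quad W_{k+1}(o,y)\leq w,\quad d(z,gz)>w'\qquad\Longrightarrow\qquad W_k(gz,gy)\leq w'. \]
\end{lem}

\begin{proof}
Suppose that $W_k(gz,gy)>w'$. Take a model containing $o,y,z,gy,gz$ and a maximizing tuple for this quantity. It has pairwise crossing walls $h_1,\dots,h_k$ separating $gz$ from $gy$, and a wall $h_0$ separating $z$ from $gz$, all of weight at least a fixed multiple of $w'$. For large $w'$ they are heavy.

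By (G3) and $z\preceq y$, the wall $h_0$ lies in $[z]$ and $[y]$ but not in $[gy]$. For $i\geq1$, the wall $h_i$ lies in $[gy]$ and $[y]$ but not in $[z]$. So $h_0$ crosses each $h_i$, as witnessed by $o,z,gy,y$. Thus $[y]$ contains $k+1$ pairwise crossing walls, and Lemma~\ref{cross} gives $w'=O(w)$. This is false if $w'$ is a sufficiently large multiple of $w$.
\end{proof}

\section{Finite asymptotic dimension}

In this section $X$ is as in Theorem~\ref{thmA}. We fix a cover $\mathcal V$ as in Corollary~\ref{colour}, and constants may also depend on $N$ and on its mesh.

\begin{prop}\label{main}
For every $0\leq k\leq\nu$ and $w\geq1$ there is a constant $C$ with the following property. Let $o\in X$ and $D\geq2$, and let $Y\subseteq B(o,D)$ be a finite set with $W_{k+1}(o,y)\leq w$ for all $y\in Y$. If $r\geq C(\log D)^\nu$, then $Y$ has a $(2\nu N)^k$-colouring whose $r$-components have diameter at most $Cr$.
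\end{prop}

\begin{proof}[Proof of Theorem \ref{thmA}]
Since $W_{\nu+1}=O(1)$, the case $k=\nu$ applies to every finite set of diameter at most $D$. Now apply Proposition~\ref{local}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{main}]
We use induction on $k$. If $k=0$, then $d(o,y)\leq W_1(o,y)\leq w$, and one colour suffices. Let $k\geq1$.

\smallskip\noindent\emph{Step 1: annuli.}
Form the exhaustion \eqref{exh} in a finite connected subgraph containing $Y$ and $o$. Take $L=Mr$, where $M\geq L_0$ is a large constant. Put
\[ A_0=Y\cap U_1,\qquad A_n=Y\cap(U_{n+1}\setminus U_n)\quad(n\geq1). \]
By Lemma~\ref{exhaust}, distinct sets $A_n$ with indices of the same parity are more than $r$ apart. Also $A_0\subseteq B(o,L)$. So it suffices to colour each $A_n$, $n\geq1$, with $\nu N(2\nu N)^{k-1}$ colours and $r$-components of diameter $O(r)$.

Fix $n\geq1$ and put $g=g_{n-1}$. By \eqref{exh} and Lemma~\ref{exhaust},
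\begin{equation}\label{annulus}
L<d(y,gy)=O(L)\qquad\text{for }y\in A_n.
\end{equation}
The functions $\theta_j(\cdot)$ below refer to this gate map.

\smallskip\noindent\emph{Step 2: types.}
We push neighbourhoods towards $o$, in the manner of \cite{SW}. For $y\in A_n$ and $0\leq s\leq\nu$, let
\[ y^s=\inf\big(A_n\cap B(y,sr)\big). \]
Then $y^s\preceq y$, and $d(y,y^s)=O(r)$ with a constant independent of $M$. By \eqref{annulus} and (G4), we can fix $M$ so that $\theta_1(y^\nu)\geq r$.

Let $Q$ be a large constant, and put
\[ w_j=Q(Q\log D)^{\nu+1-j}\qquad(1\leq j\leq\nu+1). \]
We take $C\geq Q^{\nu+1}$, so that $w_1\leq r$. The inequality $\theta_j(y^{\nu+1-j})\geq w_j$ then holds for $j=1$, and it fails for $j=\nu+1$ once $Q$ is large. So we can assign to $y$ a \emph{type} $j\in\{1,\dots,\nu\}$ such that, with $\hat y=y^{\nu-j}$,
\begin{equation}\label{type}
\theta_j(y^{\nu+1-j})\geq w_j\qquad\text{and}\qquad\theta_{j+1}(\hat y)<w_{j+1}.
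\end{equation}
Fix $j$. Let $\Gamma$ be the graph on the points of type $j$ in $A_n$, with edges joining points at distance at most $r$. All the points $\hat y$ lie within $O(D)$ of $o$.

\smallskip\noindent\emph{Step 3: large balls in $\Gamma$ have thick infima.}
If $y,y'$ are equal or adjacent, then $y^{\nu+1-j}\preceq\hat y\wedge\hat y'$. By \eqref{type} and Lemma~\ref{ultra}(1),
\[ \theta_j(\hat y\wedge\hat y')\geq w_j-O(1). \]
For arbitrary vertices $y,y',y''$, apply Lemma~\ref{ultra}(2) with upper bound $\hat y'$, and then Lemma~\ref{ultra}(1). This gives
\[ \theta_j(\hat y\wedge\hat y'')\geq\min\{\theta_j(\hat y\wedge\hat y'),\theta_j(\hat y'\wedge\hat y'')\}-O(w_{j+1}). \]
We now bisect paths, as in Gromov's tree approximation lemma. By induction on $i$,
\[ d_\Gamma(y,y')\leq2^i\quad\Longrightarrow\quad\theta_j(\hat y\wedge\hat y')\geq w_j-O\big((i+1)w_{j+1}\big). \]

Let $D''=O(D)$ be given by Corollary~\ref{colour}. Up to $O(1)$, the point $m(y,D'')$ is a meet of $q$ points $\hat y\wedge\hat y'$ with $d_\Gamma(y,y')\leq D''$. All of these are $\preceq\hat y$. A bounded number of further applications of Lemma~\ref{ultra} therefore yields
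\begin{equation}\label{thick}
\theta_j(m(y,D''))\geq w_j-O(w_{j+1}\log D)\geq w_j/2,
\end{equation}
provided that $Q$ is large.

\smallskip\noindent\emph{Step 4: induction.}
Colour $\Gamma$ with $N$ colours by Corollary~\ref{colour}. Let $B$ be a monochromatic component, and let $z$ be the associated point. Then $z\preceq y$ for all $y\in B$. By \eqref{thick} and Lemma~\ref{ultra}(1), we have $\theta_j(z)\geq w_j/2-O(1)$. So, for large $Q$, the distance $d(z,gz)$ exceeds the constant $w'$ of Lemma~\ref{drop}. Consequently,
\[ W_k(gz,gy)\leq w'\qquad\text{for all }y\in B. \]

Moreover, $g(B)$ lies within $O(D)$ of $gz$. By (G4), there is a constant multiple $r'\geq r$ of $r$ such that $d(y,y')\leq r$ implies $d(gy,gy')\leq r'$. If $C$ is large, the inductive hypothesis applies to $g(B)$, with base point $gz$ and scale $r'$. It gives a $(2\nu N)^{k-1}$-colouring of $g(B)$ whose $r'$-components have diameter $O(r)$.

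Finally, colour $y\in A_n$ by its type, its colour in $\Gamma$, and the colour of $gy$ in $g(B)$, where $B$ is the component containing $y$. An $r$-component of this colouring lies in one set $B$ and is mapped by $g$ into one $r'$-component. By \eqref{annulus}, its diameter is $O(r)$.
\end{proof}

\section{The value of the dimension}

To apply Theorem~\ref{hom}, it remains to construct a flow.

\begin{prop}\label{flow}
A connected, locally finite graph with a coarse median of finite rank has a radial flow.
\end{prop}

\begin{proof}
Form the exhaustion \eqref{exh} with $Y=X$ and $L$ a large constant. Put $f_0=\mathrm{id}$ and
\[ \rho(x)=\min\{n: x\in U_n\},\qquad f_jx=g_{\max\{\rho(x)-j,0\}}(x)\quad(j\geq1). \]
By Lemma~\ref{exhaust}(1), $\rho$ is $1$-Lipschitz, and its sublevel sets are finite. Since $g_{\rho(x)}x\approx x$, conditions i) and ii) follow from (G4) and Lemma~\ref{exhaust}(2). For iii), we show that $\rho(g_nx)=n+O(1)$ whenever $0\leq n\leq\rho(x)$.

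By (G3), $g_ng_nx\approx g_nx$. As $L$ is large, this gives $\rho(g_nx)\leq n+1$.

For the lower bound, note first that $a\preceq b$ implies $\rho(a)\leq\rho(b)+1$. Indeed, if $b\in U_i$, then $a\approx b\wedge a\preceq g_ia$ by (G2), so $a\in U_{i+1}$. Now let $\gamma$ be a geodesic from $o$ to $x$. The points $\gamma(s)\wedge x$ go from $o$ to $x$ in steps of length $O(1)$. So one of them, say $a$, satisfies $n-O(1)\leq\rho(a)\leq n$. By (G2), $a\approx a\wedge x\preceq g_nx$. Hence $\rho(g_nx)\geq\rho(a)-1\geq n-O(1)$.
\end{proof}

For groups we need a known lower bound. A group of type VFP satisfies $\vcd G\leq\asdim G$ \cite{Dr}. A group with a bounded combing is of type $\mathrm{FP}_\infty$ \cite{Al}, and so is of type VFP if its virtual cohomological dimension is finite \cite[Chapter VIII]{Br}.

\begin{proof}[Proof of Theorem \ref{thmB}]
We may assume that $X$ is an unbounded graph of bounded degree. Theorem~\ref{thmA} gives $\asdim X<\infty$, and Lemma~\ref{hd} gives $1\leq\hd X\leq\asdim X$. The reverse inequality $\asdim X\leq\hd X$ follows from Proposition~\ref{flow} and Theorem~\ref{hom}.

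For a group $G$ we obtain $\asdim G=\hd G\leq\vcd G$ from Lemma~\ref{hd}(2). By (G4) and Lemma~\ref{exhaust}(2), the sequences $n\mapsto g_nx$ in the proof of Proposition~\ref{flow} interpolate to a bounded combing of $G$. Hence also $\vcd G\leq\asdim G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
We may assume that $G$ is infinite. The first assertion follows from Lemma~\ref{hd}(2) and Theorem~\ref{hom}.

Suppose that $G$ acts geometrically on a CAT(0) space with base point $o$. Let $\rho(x)=\lfloor d(o,x)\rfloor$, and let $f_j$ move each point a distance $j$ along its geodesic to $o$, stopping at $o$. By convexity of the metric, this is a radial flow. So Theorem~\ref{hom} gives $\asdim G\leq\vcd G$. The geodesics from $o$ give a bounded combing, and the reverse inequality follows as before.

Finitely generated Coxeter groups are CAT(0) groups of finite virtual cohomological dimension \cite{Da}, and they have finite asymptotic dimension \cite{DJ}.
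\end{proof}

\end{document}
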